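\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dl}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\WP}{\omega_{WP}}

\begin{document}

\title{A uniform bound for the slope of Kodaira fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J29, 14D06, 32G15}
\keywords{Kodaira fibration, canonical class inequality, curvature of direct
images, Poincar\'e metric, Weil-Petersson metric}

\begin{abstract}
Let $f:X\to B$ be a non-isotrivial family of stable $n$-pointed curves of genus
$g$ over a curve of genus $b$, with divisor of marked points $D$ and $r$
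singular fibers. We prove that
$(K_{X/B}+D)^2<\frac{19}{20}(2g-2+n)(2b-2+r)$. In particular every Kodaira
fibration satisfies $c_1^2/c_2<3-\frac1{20}$, which answers a question of
LeBrun. We also improve the bound of Tromba and Wolpert for the holomorphic
sectional curvature of the Weil-Petersson metric by a factor that does not
depend on the genus.
\end{abstract}

\maketitle

\section{Introduction}
Let $f:X\to B$ be a Kodaira fibration, that is, a holomorphic submersion with
connected fibers from a compact complex surface onto a curve which is not
locally trivial. Its slope $c_1^2(X)/c_2(X)$ is larger than $2$, and it is
smaller than $3$ by a theorem of Liu \cite{Liu96}. Catanese and Rollenske
\cite{CR09} constructed examples of slope $8/3$. LeBrun asked whether the slopes
can be effectively bounded away from $3$, see \cite{CR09,Ca17}. We show that
they are always smaller than $59/20$. This is a special case of a uniform
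improvement of Vojta's canonical class inequality, which allows singular fibers
and marked points.

We follow the approach of Naumann \cite{Na20}, which builds on work of
Schumacher \cite{Sch98,Sch12}. One removes the marked divisor and lifts tangent
vectors horizontally with respect to the complete Poincar\'e metrics on the open
fibers. The curvatures of the relative log canonical bundle and of its adjoint
direct image then become explicit expressions in the Kodaira-Spencer form $A$.
In \cite{Na20} these expressions are used to obtain a sign. Here we estimate
their size. Slope $3$ corresponds to $|A|$ being constant on the fibers, and we
show that $|A|$ always stays a definite distance away from the constants.

\section{Geometric setup and statement of results}
Let $f:\X\to S$ be a holomorphic family of compact Riemann surfaces of genus $g$
over a Riemann surface $S$, and let $\DD\subset\X$ be a union of $n\ge0$ disjoint
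sections. We assume that
$$
e:=2g-2+n>0
$$
and put $\X'=\X\setminus\DD$. We use local coordinates $(z,s)$ with $f(z,s)=s$.
Each open fiber $X'_s$ has a complete metric of curvature $-1$ and area $2\pi e$.
We write its area form as
$$
dV=\mi\rho\,dz\wedge d\bar z,\qquad \dl_z\dl_{\bar z}\log\rho=\rho .
$$
The induced metric on $K_{\X'/S}$ has curvature form
$\omega_{\X'}=\mi\dl\dbar\log\rho$. The \emph{horizontal lift} of $\dl_s$ is the
lift that is $\omega_{\X'}$-orthogonal to the fibers, namely
$$
v=\dl_s+a\,\dl_z,\qquad a=-\rho^{-1}\dl_s\dl_{\bar z}\log\rho .
$$
It defines the \emph{Kodaira-Spencer form} and the \emph{geodesic curvature}
$$
A=\dbar v|_{X'_s},\qquad \varphi=\langle v,v\rangle_{\omega_{\X'}} .
$$
We identify the Beltrami differential $A$ with its coefficient $\dl_{\bar z}a$.
Norms $\|\cdot\|$ without a subscript are $L^2$-norms on a fiber. The
Weil-Petersson form of the family is
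$$
\WP=\|A\|^2\,\mi\,ds\wedge d\bar s .
$$

Our first result comes from the curvature formula for
$f_*(K_{\X/S}^{\otimes2}\otimes\DD)$.

\begin{theorem}\label{curv}
At every point of $S$ where $\|A\|\neq0$ we have
$$
\dl_s\dl_{\bar s}\log\|A\|^2\ \ge\ \frac{64}{63}\cdot\frac{\|A\|^2}{\pi e}.
$$
\end{theorem}

With $1$ in place of $64/63$ this is the bound of Tromba \cite{Tr86} and Wolpert
\cite{Wo86} for the holomorphic sectional curvature. Theorem \ref{curv} already
answers LeBrun's question, with the bound $3-\frac1{64}$ (Remark \ref{weak}). We
get a larger gap by combining the same fiberwise computation with Royden's
theorem on the Teichm\"uller metric.

\begin{theorem}\label{schwarz}
If $S$ is the unit disc, then the mean geodesic curvature satisfies
$$
\frac1{2\pi e}\int_{X'_s}\varphi\,dV=\frac{\|A\|^2}{2\pi e}
\ <\ \frac{19}{20}\cdot\frac1{(1-|s|^2)^2}.
$$
\end{theorem}

The non-strict inequality with constant $1$ follows from Royden's theorem
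\cite{Ro71} and Linch's comparison of the Weil-Petersson and Teichm\"uller
metrics \cite{Lin74}. Integration over the base gives the main application.

\begin{theorem}\label{cci}
Let $f:X\to B$ be a non-isotrivial family of stable $n$-pointed curves of genus
$g$ over a smooth projective curve of genus $b$, with smooth general fiber. Let
$D$ be the sum of the marked sections and $r$ the number of singular fibers.
Then
$$
(K_{X/B}+D)^2\ <\ \frac{19}{20}\,(2g-2+n)(2b-2+r).
$$
\end{theorem}

Vojta \cite{Vo88} proved $K_{X/B}^2\le(2g-2)(2b-2+r)$ for $n=0$. Tan \cite{Ta95}
and Liu \cite{Liu96} showed that this inequality is strict. To our knowledge, no
constant smaller than $1$ was known to work for all genera, even when $r=0$.

\begin{corollary}\label{kod}
A Kodaira fibration $f:X\to B$ with fiber genus $g$ and base genus $b$ satisfies
$$
\frac{c_1^2(X)}{c_2(X)}<\frac{59}{20}
\qquad\text{and}\qquad
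\operatorname{sign}(X)<\frac{19}{15}\,(g-1)(b-1).
$$
\end{corollary}

We do not determine the optimal constants. The one in Theorem \ref{cci} is at
least $5/6$ (Remark \ref{wiman}), and the supremum of the slopes of Kodaira
fibrations lies between $8/3$ and $59/20$.

The fiberwise computation uses two ideas from elsewhere. The principle that the
zeros of a holomorphic section keep its norm uniformly away from the constants is
Hedenmalm's geometric zero packing \cite{He20}. The two identities in Proposition
\ref{moments} are the lowest crossing equations of the bootstrap for hyperbolic
surfaces, due to Bonifacio \cite{Bo22} and Kravchuk, Maz\'a\v{c} and Pal
\cite{KMP2024}, who use them to bound eigenvalues. We derive them on the open
fibers and turn them into bounds for the Green operator and for the distribution
of $|A|$. The use of a Schwarz lemma for the Weil-Petersson metric to bound
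$K_{X/B}^2$ is taken from \cite{Liu96}.

\section{Preparations}
\subsection{Differentials on the open fibers}\label{calc}
We fix a fiber $C=X'_s$. A section $\sigma$ of $K_C^{k}$,$k\in\mathbb{Z}$, is said to have \emph{weight} $k$. Its pointwise norm
$|\sigma|$ is $\rho^{-k/2}$ times the modulus of its coefficient. We put
$$
\nabla\sigma=\rho^{k}\,\dl_z(\rho^{-k}\sigma),\qquad
\nb\sigma=\rho^{-1}\dl_{\bar z}\sigma .
$$
These sections have weights $k+1$ and $k-1$, and both operators satisfy the
Leibniz rule. On functions, $\Box=-\nb\nabla=-\nabla\nb$ is the non-negative
complex Laplacian. The equation for $\rho$ gives
\begin{equation}\label{comm}
\nb\nabla\sigma=\nabla\nb\sigma-k\sigma .
\end{equation}

Let $\mathcal{Q}(C)$ be the space of integrable holomorphic quadratic
differentials on $C$. These are the ones with at most simple poles at the
punctures. Near a puncture there is a coordinate $w=x+\mi y$ modulo
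$\mathbb{Z}$ with $\rho=1/(2y^2)$, and $q\in\mathcal{Q}(C)$ has the form
$\sum_{j\ge1}c_j\exp(2\pi\mi jw)\,dw^2$. Hence $q$, its conjugate, their products
and all covariant derivatives of these decay exponentially in $y$. For such
sections, integration by parts has no boundary terms, and the adjoint of $\nabla$
is $-\nb$. Thus \eqref{comm} implies
\begin{equation}\label{bochner}
\|\nabla\sigma\|^2=\|\nb\sigma\|^2+k\|\sigma\|^2 .
\end{equation}
If in addition $\sigma$ is holomorphic, induction on $j\ge1$ gives
\begin{equation}\label{ladder}
\nb\nabla^j\sigma=-c_{k,j}\nabla^{j-1}\sigma,\qquad
\|\nabla^j\sigma\|^2=c_{k,j}\|\nabla^{j-1}\sigma\|^2,\qquad
c_{k,j}=jk+\tbinom j2 .
\end{equation}

\subsection{Kodaira-Spencer forms and the curvature formula}
The form $A$ is bounded on each fiber and represents the Kodaira-Spencer class of
$\dl_s$ for the pointed family \cite{Sch98}, \cite[Section 3.5]{Na20}. It is also
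harmonic. Indeed, the definition of $a$ gives
$\rho^{-1}\dl_z(\rho a)=-\dl_s\log\rho$. Applying $\dl_{\bar z}$ we get
$\rho^{-1}\dl_z(\rho A)+\rho a=\rho a$. Therefore
\begin{equation}\label{qA}
q:=\rho\,\overline{A}\,dz^2
\end{equation}
is holomorphic. Since $|q|=|A|$ is bounded and the area is finite,
$q\in\mathcal{Q}(X'_s)$.

The vector bundle $E=f_*(K_{\X/S}^{\otimes2}\otimes\DD)$ has fibers
$\mathcal{Q}(X'_s)$ and carries the $L^2$-metric. We denote the
$ds\wedge d\bar s$-component of its curvature by $\Theta$.

\begin{proposition}\label{formula}
On each fiber, $\varphi$ is bounded together with its first and second covariant
derivatives, and
\begin{equation}\label{phi}
(1+\Box)\varphi=|A|^2 .
\end{equation}
The $L^2$-metric on $E$ is smooth, and for $\psi\in\mathcal{Q}(X'_s)$ we have
\begin{equation}\label{Theta}
\langle\Theta\psi,\psi\rangle=\int_{X'_s}\varphi\,|\psi|^2\,dV
+\big\langle(1+\Box)^{-1}(\rho^{-1}A\psi),\,\rho^{-1}A\psi\big\rangle .
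\end{equation}
\end{proposition}

This is \cite[Theorem 1 and Section 4]{Na20} for one-dimensional fibers and the
twist $K_{\X/S}$. We have identified the $K$-valued $(0,1)$-form $A\cup\psi$ with
the function $\rho^{-1}A\psi$. For families of curves the formulas go back to
Wolpert \cite{Wo86}. Integration of \eqref{phi} gives
$\int\varphi\,dV=\|A\|^2$, which is the equality in Theorem \ref{schwarz}.

\subsection{Bounded representatives}
We use Royden's theorem in the following form, see \cite{Ro71} and, for punctured
surfaces, \cite[Chapter 7]{Ga87}. It says that the classifying map does not
increase lengths from the Poincar\'e metric to the Teichm\"uller metric.

\begin{proposition}\label{royden}
Let $S$ be the unit disc. For each $s\in S$ there is a measurable Beltrami
differential $\mu$ on $X'_s$ with $\|\mu\|_\infty\le(1-|s|^2)^{-1}$ and
$$
\int_{X'_s}(\mu-A)\,\psi\;\mi\,dz\wedge d\bar z=0
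\qquad\text{for all }\psi\in\mathcal{Q}(X'_s).
$$
\end{proposition}

We need two standard consequences.

\begin{lemma}\label{two}
Let $S$ be the unit disc. Then the function $u=|A|$ on $C=X'_0$ satisfies
$$
\int_Cu^2\,dV\le\int_Cu\,dV\qquad\text{and}\qquad u\le3 .
$$
\end{lemma}

\begin{proof}
Take $\mu$ from Proposition \ref{royden}, so that $\|\mu\|_\infty\le1$. The first
inequality follows by choosing for $\psi$ the differential \eqref{qA}.

For the second, write $C=\Delta/\Gamma$, where $\Delta$ is the unit disc and
$0\in\Delta$ lies over a given point of $C$. Choose for $\psi$ the Poincar\'e
series $\sum_{\gamma\in\Gamma}\gamma'(z)^2dz^2\in\mathcal{Q}(C)$. Unfolding the
integral gives $\int_\Delta(\mu-A)\,dx\,dy=0$. On $\Delta$, the bounded function
$A$ is $(1-|z|^2)^2$ times an antiholomorphic function. By the mean value
property,
$$
\int_\Delta A\,dx\,dy=A(0)\int_\Delta(1-|z|^2)^2\,dx\,dy=\frac\pi3\,A(0).
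$$
Since $|\int_\Delta\mu\,dx\,dy|\le\pi$, we get $|A(0)|\le3$.
\end{proof}

The proofs of Theorems \ref{curv} and \ref{schwarz} are given in Section
\ref{comp}. We first deduce the global statements from them.

\section{Families of stable pointed curves: The canonical class inequality}
Let $f:X\to B$ be as in Theorem \ref{cci}, and let $B'\subset B$ be the locus of
smooth fibers. Over $B'$ we have
$\omega_{\X'}^2=2\varphi\,dV\wedge\mi\,ds\wedge d\bar s$, so the fiber integral
of $(\omega_{\X'}/2\pi)^2$ equals $\WP/2\pi^2$. This form is the first Chern form
of a metric on the Deligne pairing $\langle K_{X/B}+D,K_{X/B}+D\rangle$ which
extends continuously to $B$. This is a theorem of Wolpert \cite{Wo90} for $n=0$;
for pointed curves see \cite{Wo07,Fr09}. The local weights of the metric are
continuous and subharmonic, so its curvature has no point masses. Hence
\begin{equation}\label{kappa}
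(K_{X/B}+D)^2=\frac1{2\pi^2}\int_{B'}\WP .
\end{equation}

\begin{proof}[Proof of Theorem \ref{cci}]
The universal cover of $B'$ has a non-constant holomorphic map to Teichm\"uller
space, which is a bounded domain. So this cover is the unit disc. By the
Gauss-Bonnet formula, the invariant form $(1-|s|^2)^{-2}\,\mi\,ds\wedge d\bar s$
has integral $\pi(2b-2+r)$ over $B'$. Theorem \ref{schwarz} and \eqref{kappa} now
give
\[
(K_{X/B}+D)^2<\frac1{2\pi^2}\cdot\frac{19}{20}\cdot2\pi e\cdot\pi(2b-2+r)
=\frac{19}{20}\,e\,(2b-2+r).\qedhere
\]
\end{proof}

The theorem also applies to relatively minimal semistable fibrations, because
their relative canonical bundle is pulled back from the stable model.

\begin{remark}\label{weak}
Let $S$ be the unit disc and $h=\|A\|^2/2\pi e$. Theorem \ref{curv} says that
$\dl_s\dl_{\bar s}\log h\ge2\cdot\frac{64}{63}\,h$ wherever $h>0$. Ahlfors' lemma
then gives $h\le\frac{63}{64}(1-|s|^2)^{-2}$. So the curvature formula alone,
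without Royden's theorem, yields
$(K_{X/B}+D)^2\le\frac{63}{64}\,e\,(2b-2+r)$.
\end{remark}

\begin{remark}\label{wiman}
The Wiman-Edge pencil on the quintic del Pezzo surface has genus $6$, twenty
simple base points and five singular members, all of them stable \cite{DFL18}.
Blowing up the base points gives $X\to\mathbb{P}^1$ with $K_X^2=-15$. Thus
$K_{X/B}^2=K_X^2+8(g-1)=25$, while $(2g-2)(2b-2+r)=30$. So the constant in
Theorem \ref{cci} cannot be lowered below $5/6$.
\end{remark}

\section{The case of a Kodaira fibration}
Corollary \ref{kod} is contained in the following statement, since a Kodaira
fibration has $g,b\ge2$ and $c_2(X)=(2g-2)(2b-2)>0$.

\begin{corollary}
Let $X$ be a smooth projective surface and $f:X\to B$ a non-isotrivial,
relatively minimal, semistable fibration of genus $g\ge2$ with $r$ singular
fibers. Then
$$
c_1^2(X)<\frac{59}{20}\,c_2(X)+\frac{19}{10}\,(g-1)\,r .
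$$
If $r=0$, then $\operatorname{sign}(X)<\frac{19}{15}(g-1)(b-1)$.
\end{corollary}

\begin{proof}
Put $N=(2g-2)(2b-2)$ and let $\delta\ge0$ be the number of nodes in the fibers.
Then $c_1^2(X)=K_{X/B}^2+2N$ and $c_2(X)=N+\delta$. By Theorem \ref{cci},
$$
K_{X/B}^2<\tfrac{19}{20}N+\tfrac{19}{10}(g-1)r,
$$
and the first claim follows. If $r=0$, the signature theorem gives
$3\operatorname{sign}(X)=c_1^2-2c_2=K_{X/B}^2<\frac{19}{20}N$.
\end{proof}

In particular, if $c_1^2(X)=3c_2(X)$, then $\frac{19}{10}(g-1)r>\frac1{20}N$. So
such a fibration on a ball quotient has more than $(2b-2)/19$ singular fibers.

\section{Computation on a fiber}\label{comp}
\subsection{Setup}
Let $C$ be a hyperbolic Riemann surface of finite area $2\pi e$, and let
$0\ne q\in\mathcal{Q}(C)$. All integrals are taken over $C$ with respect to $dV$.
We put
$$
u=|q|,\qquad F=u^2,\qquad q_j=\nabla^jq,\qquad m_j=\langle\Box^jF,F\rangle .
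$$
The section $q^*=\rho^{-2}\bar q$ has weight $-2$ and satisfies $\nabla q^*=0$
and $F=qq^*$. Hence $\nabla^jF=q_jq^*$. By \eqref{ladder} we have $\nb q_1=-2q$
and $\nb q_2=-5q_1$. Since $\nb q^*=\rho^{-3}\bar q_1$, we obtain
\begin{equation}\label{DF}
|\nabla^jF|=|q\,q_j|,\qquad \Box F=2F-|q_1|^2 .
\end{equation}
The integrations by parts below are justified by Section \ref{calc}.

\subsection{Moment identities}
\begin{proposition}\label{moments}
We have
\begin{equation}\label{sum}
m_1=m_0,\qquad 2m_3-19m_2+24m_1=0 .
\end{equation}
Moreover, $m_2=\int|q_1|^4$.
\end{proposition}

\begin{proof}
We compute $\|\nabla^jF\|^2$ in two ways. From \eqref{comm} we get
$\nb\nabla^2F=-\nabla(\Box+1)F$. Applying \eqref{bochner} in weights $1$ and $2$
gives
\begin{equation}\label{first}
\begin{aligned}
\|\nabla F\|^2&=m_1,\\
\|\nabla^2F\|^2&=\|\Box F\|^2+\|\nabla F\|^2=m_2+m_1,\\
\|\nabla^3F\|^2&=\|\nabla(\Box+1)F\|^2+2\|\nabla^2F\|^2=m_3+4m_2+3m_1 .
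\end{aligned}
\end{equation}

For the second computation, put
$$
Q=q^2,\qquad R=q\,q_2-\tfrac54\,q_1^2 .
$$
These are holomorphic of weights $4$ and $6$, because $\nb R=-5qq_1+5qq_1=0$. We
have $\|Q\|^2=m_0$, so \eqref{ladder} gives
$$
\|\nabla Q\|^2=4m_0,\quad\|\nabla^2Q\|^2=36m_0,\quad
\|\nabla^3Q\|^2=540m_0,\quad\|\nabla R\|^2=6\|R\|^2 .
$$
Furthermore, $\langle\nabla^2Q,R\rangle=-\langle\nabla Q,\nb R\rangle=0$ and
$\langle\nabla^3Q,\nabla R\rangle=6\langle\nabla^2Q,R\rangle=0$. By the Leibniz
rule,
$$
\nabla^2Q=2qq_2+2q_1^2,\qquad\nabla^3Q=2qq_3+6q_1q_2,\qquad
\nabla R=qq_3-\tfrac32q_1q_2 .
$$
Together with $qq_1=\frac12\nabla Q$, we therefore have the orthogonal
decompositions
$$
qq_2=\tfrac5{18}\nabla^2Q+\tfrac49R,\qquad
qq_3=\tfrac16\nabla^3Q+\tfrac23\nabla R,\qquad
q_1^2=\tfrac29\nabla^2Q-\tfrac49R .
$$
Comparing with \eqref{DF} and \eqref{first}, we find
$$
m_1=m_0,\qquad m_2+m_1=\tfrac{25}9m_0+\tfrac{16}{81}\|R\|^2,\qquad
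m_3+4m_2+3m_1=15m_0+\tfrac83\|R\|^2 .
$$
Elimination of $\|R\|^2$ gives \eqref{sum}. Finally,
$\|q_1^2\|^2=\frac{16}9m_0+\frac{16}{81}\|R\|^2=m_2$.
\end{proof}

Both theorems rest on the following consequence.

\begin{lemma}\label{L4}
We have $m_2\le8m_1$. Equivalently,
$$
\int|\nabla q|^4\le8\int|q|^4 .
$$
\end{lemma}

\begin{proof}
Put $x=m_2/m_1$. The Cauchy-Schwarz inequality gives $m_2^2\le m_1m_3$. So
\eqref{sum} implies $0\ge2x^2-19x+24=(2x-3)(x-8)$.
\end{proof}

\subsection{The curvature estimate}
\begin{proposition}\label{green}
We have
$$
\big\langle(1+\Box)^{-1}F,F\big\rangle\ \ge\
\frac{64}{63}\cdot\frac1{2\pi e}\Big(\int F\Big)^2 .
$$
\end{proposition}

\begin{proof}
Since $C$ is complete and has finite area, $\Box$ is essentially self-adjoint and
its kernel consists of the constants. Let $\nu$ be the spectral measure of $F$ on
$[0,\infty)$. Its moments are the $m_j$, and its mass at $0$ is
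$\nu_0=(\int F)^2/2\pi e$.

By Lemma \ref{L4}, the probability measure $t\,d\nu(t)/m_1$ on $(0,\infty)$ has
mean at most $8$. We apply Jensen's inequality to the decreasing convex functions
$1/t$ and $1/(t(1+t))$, and use $m_1=m_0$. This gives
$$
m_0-\nu_0=\int_{t>0}d\nu\ge\frac{m_0}8,\qquad
\int_{t>0}\frac{d\nu}{1+t}\ge\frac{m_0}{72}.
$$
The first inequality says that $m_0\ge\frac87\nu_0$. Hence
$\int(1+t)^{-1}d\nu\ge\nu_0+\frac1{63}\nu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv}]
By Serre duality, the Kodaira-Spencer class of $\dl_s$ is a local holomorphic
section of $E^*$. It is the functional
$\psi\mapsto\int A\psi\,\mi\,dz\wedge d\bar z=\langle\psi,q\rangle$, with $q$ as
in \eqref{qA}, and its norm is $\|q\|=\|A\|$. The curvature inequality for a
holomorphic section of $E^*$ gives
$$
\dl_s\dl_{\bar s}\log\|A\|^2\ge\frac{\langle\Theta q,q\rangle}{\|q\|^2}.
$$
For this $q$ we have $\rho^{-1}Aq=|A|^2=F$, and $\varphi=(1+\Box)^{-1}F$ by
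\eqref{phi}. So the two terms in \eqref{Theta} are equal. By Proposition
\ref{green},
\[
\langle\Theta q,q\rangle=2\big\langle(1+\Box)^{-1}F,F\big\rangle
\ge\frac{64}{63}\cdot\frac{\|A\|^4}{\pi e}.\qedhere
\]
\end{proof}

\subsection{The distribution of the norm}
Next we remove the derivatives from Lemma \ref{L4}, so that it becomes a
condition on the values of $u$ alone.

\begin{lemma}\label{level}
Let $p:[0,\infty)\to\mathbb{R}$ be a bounded Borel function and
$P(t)=4\int_0^t\tau\,p(\tau)\,d\tau$. Then
$$
\int\big(P(u)-p(u)^2-2u^4\big)\le0 .
$$
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{flux}
\int P(u)=\int p(u)\,|q_1|^2 .
\end{equation}
Each side is the integral of $p$ against a finite Borel measure on $(0,\infty)$,
because the zeros of $q$ form a null set. So we may assume that $p$ is smooth
with compact support in $(0,\infty)$. Then $\chi(y)=P(\sqrt y)/y$ is smooth and
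vanishes near $0$, so $\chi(F)$ has compact support in $C$. By \eqref{DF},
$$
\int\chi(F)\,\big(2F-|q_1|^2\big)=\int\chi(F)\,\Box F
=\int\chi'(F)\,|\nabla F|^2=\int\chi'(F)\,F\,|q_1|^2 .
$$
Since $F\chi(F)=P(u)$ and $\chi(F)+F\chi'(F)=2p(u)$, this is \eqref{flux}.

The lemma now follows from $p(u)|q_1|^2\le p(u)^2+\frac14|q_1|^4$ and Lemma
\ref{L4}.
\end{proof}

We make the following choice:
\begin{equation}\label{choice}
p(t)=\begin{cases}
\frac1{10}\,(61-66t+12t^2)&\text{for }0\le t\le\frac{11}{10},\\[2pt]
0&\text{for }t>\frac{11}{10}.
\end{cases}
\end{equation}

\begin{lemma}\label{poly}
For the function \eqref{choice} and all $t\in[0,3]$ we have
$$
H(t):=40(t-1)^2-2+P(t)-p(t)^2-2t^4>0 .
$$
\end{lemma}

\begin{proof}
Let $t\le\frac{11}{10}$. Then $P(t)=\frac1{10}(122t^2-88t^3+12t^4)$, and
\begin{align*}
100H(t)&=79+52t-600t^2+704t^3-224t^4\\
&=4+(6t-5)^2(3+9t-6t^2)+t\,(7-18t+20t^2-8t^3).
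\end{align*}
The factor $3+9t-6t^2$ is positive on $[0,\frac32]$. The cubic in the last term
has derivative $-24(t-\frac56)^2-\frac43<0$, and its value at $\frac{11}{10}$ is
$0.752$. So $100H(t)\ge4$.

Now let $\frac{11}{10}<t\le3$. Then $p(t)=0$ and
$P(t)=P(\frac{11}{10})=4.80612$. With $x=t-1\in[0,2]$ we have
$$
40(t-1)^2-2-2t^4=-4+2(2-x)(x^3+6x^2-2x).
$$
Here $0\le2(2-x)\le4$ and $x^3+6x^2-2x\ge6x^2-2x\ge-\frac16$. Hence
$H(t)>4.8-4-\frac23>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schwarz}]
After an automorphism of the disc we may assume that $s=0$. We may also assume
that $A$ is not identically zero on $C=X'_0$. We take $q$ as in \eqref{qA}, so
that $u=|A|$. By Lemma \ref{two} we have $u\le3$, and so $\int H(u)>0$ by Lemma
\ref{poly}. Together with Lemma \ref{level} this gives
$$
\int(u-1)^2>\frac1{20}\cdot2\pi e .
$$
On the other hand, the first inequality of Lemma \ref{two} implies
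$$
\int(u-1)^2=2\pi e-\int u^2+2\int(u^2-u)\le2\pi e-\|A\|^2 .
$$
Therefore $\|A\|^2<\frac{19}{20}\cdot2\pi e$.
\end{proof}

\end{document}
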